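\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,enumerate}
\usepackage[colorlinks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\arcosh}{arcosh}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Growth of Markov numbers]{Zagier's conjecture on the growth of Markov numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
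We prove Zagier's conjecture that the $n$-th Markov number is asymptotic to $\frac13\exp\sqrt{n/C_0}$, where $C_0=0.180717\ldots$. The uniqueness conjecture of Frobenius is not assumed. We show instead that it holds for all but $O(n^{7/16+\eps})$ of the first $n$ Markov numbers. For every hyperbolic once-punctured torus we count the simple closed geodesics of length at most $L$ with error $o(L)$, and we continue the Dirichlet series of their lengths meromorphically to~$\C$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mc M(x)$ denote the number of \emph{Markov triples} up to $x$, that is, of integer solutions of
\[
 p^2+q^2+r^2=3pqr,\qquad 1\le p\le q\le r\le x,
\]
and let $m_1<m_2<\cdots$ be the \emph{Markov numbers} $1,2,5,13,29,\ldots$, the distinct values of~$r$. Zagier \cite{Zagier} proved in 1982 that
\begin{equation}\label{zagier}
 \mc M(x)=C_0(\log 3x)^2+O\big(\log x\,(\log\log x)^2\big),\qquad C_0=0.180717\ldots.
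\end{equation}
His computations led him to conjecture that the error is $o(\log x)$. The uniqueness conjecture of Frobenius \cite{Frobenius} predicts that each Markov number is the largest entry of only one triple. If this is so, then Zagier's conjecture is equivalent to
\begin{equation}\label{conj}
 m_n\sim \tfrac13\exp\sqrt{n/C_0}.
\end{equation}

Markov numbers describe the worst approximable irrational numbers \cite{Aigner}. By work of Cohn \cite{Cohn} they also give the lengths $\ell$ of the simple closed geodesics on the modular torus, through $2\cosh(\ell/2)=3m$. Thus \eqref{zagier} is an instance of the problem of estimating the number $N_X(L)$ of simple closed geodesics of length at most $L$ on a hyperbolic surface~$X$.

There are two obstacles to \eqref{conj}, namely the error term and the possible repetitions. The following was known about them.

McShane and Rivin \cite{MR1,MR2} show that for a once-punctured torus $X$ the lengths define a norm on homology. They deduce $N_X(L)=c_XL^2+O(L\log L)$, which removes one factor $\log\log x$ from \eqref{zagier}. To our knowledge this is the best error term so far. Even under the uniqueness conjecture it determines $m_n$ only up to a factor $n^{O(1)}$.

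Mirzakhani \cite{Mirzakhani} finds the leading term of $N_X$ for all surfaces of finite area, and Eskin, Mirzakhani and Mohammadi \cite{EMM} save a small power of $L$ for closed surfaces. Gamburd, Magee and Ronan \cite{GMR} obtain the leading term for the Markov--Hurwitz equations. For \eqref{conj} one has to save more than a full factor~$L$.

Baragar \cite{Baragar}, Button \cite{Button} and Schmutz \cite{Schmutz} prove uniqueness for Markov numbers that are prime or satisfy related conditions. However, almost all Markov numbers are composite, by Bourgain, Gamburd and Sarnak \cite{BGS}. Doan, Li and Nguyen \cite{DLN} use the shape of the norm ball to bound the multiplicity of a Markov number $m$ by $O((\log\log m)^2)$. We know of no earlier proof that a positive proportion of the Markov numbers is unique.

Our first main result is \eqref{conj} with a rate. Throughout, $\eps>0$ is arbitrarily small.

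\begin{mainthm}\label{thmA}
We have
\[
 m_n=\tfrac13\exp\Big(\sqrt{n/C_0}+O\big((\log n)^{-5/6+\eps}\big)\Big).
\]
\end{mainthm}

It follows from two theorems, one for each obstacle.

\begin{mainthm}[Theorem~\ref{thm:count} below]\label{thmB}
For every hyperbolic once-punctured torus~$X$,
\[
 N_X(L)=c_XL^2+O\big(L(\log L)^{-1/3+\eps}\big).
\]
For the modular torus $1/3$ may be replaced by $5/6$, so that
\[
 \mc M(x)=C_0(\log 3x)^2+O\big(\log x\,(\log\log x)^{-5/6+\eps}\big).
\]
\end{mainthm}

\begin{mainthm}[Theorem~\ref{thm:repeat} below]\label{thmC}
The number of Markov triples up to $x$ that share their largest entry with another Markov triple is $O((\log x)^{7/8+\eps})$.
\end{mainthm}

For general tori only a logarithmic improvement of Theorem~\ref{thmB} is possible, as we will see in Section~\ref{sec:sharp}.

\begin{mainprop}\label{propD}
For a dense set of tori $X$ in Teichm\"uller space, the difference $N_X(L)-c_XL^2$ is not $o(L/\log L)$.
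\end{mainprop}

Our treatment of Dehn twists parallels the work of Fedosova and Pohl \cite{FP} on twisted Selberg zeta functions, which also motivates Proposition~\ref{prop:zeta} below. They collect consecutive powers of a parabolic element into one block, bound the lengths of such blocks, expand at the parabolic fixed point, and evaluate the leading terms in closed form. This succeeds whenever the parabolic elements act without expansion, Jordan blocks being allowed.

In our problem the Fuchsian group is $\PSL_2(\Z)$, acting as the mapping class group, and the parabolic elements are the powers of Dehn twists. On \emph{traces} a twist acts with an expanding eigenvalue. On \emph{lengths} it acts as a unipotent Jordan block, up to an exponentially small error (Lemma~\ref{lem:twist} below). The first term of this expansion yields a polygonal model for the lengths, and the second term tells two long blocks apart. The bounds on block lengths come from linear forms in logarithms (Lemmas~\ref{lem:excursion} and~\ref{lem:deep} below). The errors decay so fast that no transfer operator is needed. As a by-product we obtain the meromorphic continuation of $\sum\ell^{-s}$, summed over the simple closed geodesics (Proposition~\ref{prop:zeta} below).

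Several other ingredients have earlier sources. The comparison of the Markov tree with lattice points in triangles is Zagier's. The corners and the flatness of the norm ball were found by McShane and Rivin, and Gaster \cite{Gaster} computed the slopes at the corners. Parabolic blocks also appear in \cite{GMR}. The rank argument in Section~\ref{sec:repeat} is the linear case of the determinant method of Bombieri and Pila \cite{BP}. The passage to primitive vectors is modelled on Walfisz's treatment of Euler's function \cite{Walfisz}.

We do not prove the uniqueness conjecture itself. Nor do we reach the error $O((\log x)^{1/2+\eps})$ that Zagier's tables suggest, see \cite[D12]{Guy}.

\section{Preliminaries}

\subsection{Simple closed geodesics}
Let $X$ be a complete hyperbolic once-punctured torus of finite area, and identify $H_1(X,\Z)$ with $\Z^2$. The unoriented simple closed geodesics correspond bijectively to the pairs $\pm v$ of primitive vectors. Let $\|v\|$ be \emph{half} the length of the geodesic of~$v$. By \cite{MR1,MR2} this function extends to a norm on $\R^2$. We write $\mc B$ for its unit ball, and $|\xi|$ for the dual norm of a linear form~$\xi$.

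For primitive $v$ put $t(v)\coloneqq 2\cosh\|v\|$. For each basis $(u,v)$ of $\Z^2$ we have Fricke's identities
\begin{equation}\label{fricke}
\begin{gathered}
 t(v+u)+t(v-u)=t(u)t(v),\\
 t(u)^2+t(v)^2+t(u+v)^2=t(u)t(v)t(u+v).
\end{gathered}
\end{equation}
By the first one, the values of $t$ at $u$, $v$ and $u+v$ determine all others.

\subsection{Markov numbers}\label{sec:markov}
The \emph{modular torus} is given by $t(u)=t(v)=t(u+v)=3$ for one basis. In this case $t$ is integer-valued, and the group $G$ of elements of $\GL_2(\Z)$ preserving $t$ has order~$12$. Its orbits on primitive vectors correspond bijectively to the Markov triples, the triple of $v$ having largest entry $t(v)/3$. All orbits but two have $12$ elements. See \cite{Cohn,Aigner,MR2}. Hence
\begin{equation}\label{markovcount}
 \mc M(x)=\tfrac1{12}\#\big\{v \text{ primitive}\ \big\vert\ \|v\|\le\arcosh(3x/2)\big\}+O(1).
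\end{equation}

\subsection{Cones}\label{sec:cones}
Let $(u,v)$ be a basis with $\|u+v\|\ge\|u-v\|$. Solving \eqref{fricke} for $t(u+v)$ gives
\begin{equation}\label{cosh}
 \cosh\|u+v\|=\cosh\|u\|\cosh\|v\|+\sqrt{P^2-1},\qquad P\coloneqq\sinh\|u\|\sinh\|v\|.
\end{equation}
Thus $\|u+v\|>\max(\|u\|,\|v\|)$. By convexity of the norm, the bases $(u,u+v)$ and $(u+v,v)$ again satisfy the hypothesis. We write $[u,v]\coloneqq\R_{\ge0}u+\R_{\ge0}v$, and call $[u,u+v]$ and $[u+v,v]$ the \emph{children} of $[u,v]$.

Among all triples $e_1,e_2,e_3$ that generate $\Z^2$ and have sum zero, choose one with $\sum\|e_i\|$ minimal. Then the bases $(e_i,-e_j)$, $i\ne j$, satisfy the hypothesis, and the six sets $[e_i,-e_j]$ tile the plane. A \emph{cone} is one of these sets or one of their descendants. Each primitive vector in the interior of a cone $[u,v]$ is the sum of the generators of a cone contained in it. Hence $u+v$ is the shortest lattice vector in the interior.

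The \emph{depth}, \emph{thickness} and \emph{defect} of a cone $C=[u,v]$ are
\[
 \sigma(C)\coloneqq\|u+v\|,\quad a(C)\coloneqq\min(\|u\|,\|v\|),\quad \delta(C)\coloneqq\|u\|+\|v\|-\|u+v\|.
\]
The thickness of a child is at least that of its parent. The \emph{chord} $\xi_C$ is the linear form that agrees with the norm at $u$ and~$v$.

For large $S$, the rays through the lattice vectors of norm at most $S$ cut the plane into $O(S^2)$ cones. We denote the set of these by $\mc P_S$. A cone $C=[u,v]\in\mc P_S$ has depth in $(S,2S]$, and its longer generator has norm in $(S/2,S]$. Its angle is $\asymp(\|u\|\|v\|)^{-1}\asymp(a(C)S)^{-1}$. Therefore, for $S'\ge S$,
\begin{equation}\label{children}
 \#\{D\in\mc P_{S'}\mid D\subseteq C\}\ll \frac{S'^2}{a(C)S}.
\end{equation}

\subsection{Linear forms in logarithms}
Let $\hgt$ be the absolute logarithmic height. Liouville's inequality states that $\log|\alpha|\ge-d\hgt(\alpha)$ for algebraic $\alpha\ne0$ of degree~$d$. We also use the following case of the theorem of Baker and W\"ustholz \cite{BW}. Let $n\le4$, let $\alpha_1,\ldots,\alpha_n>0$ lie in a real number field of degree at most~$4$, and let $b_i$ be integers with $|b_i|\le H$, where $H\ge2$. If $\Lambda=\sum b_i\log\alpha_i$ is not zero, then
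\begin{equation}\label{baker}
 \log|\Lambda|\ge-c\,\log H\prod_{i=1}^n\max\big(1,\hgt(\alpha_i)\big)
\end{equation}
with an absolute constant~$c$.

\subsection{Further notations}
Implied constants may depend on $X$ and~$\eps$. We write $\mu$ for the M\"obius function, $e(x)\coloneqq e^{2\pi ix}$ and $\psi(x)\coloneqq x-\lfloor x\rfloor-\frac12$. For real $x_1,\ldots,x_N$ and $H\ge1$, the Erd\H{o}s--Tur\'an and Koksma inequalities give
\begin{equation}\label{ET}
 \sum_{n\le N}\psi(x_n)\ll\frac NH+\sum_{1\le h\le H}\frac1h\Big|\sum_{n\le N}e(hx_n)\Big|.
\end{equation}

\section{Expansion of lengths at parabolic fixed points}

Throughout this section let $X$ be any once-punctured torus. We will show that the norm is very nearly linear on each deep cone, and that different cones have different chords.

\begin{prop}\label{prop:chords}
Let $C=[u,v]$ be a cone of depth~$\sigma$.
\begin{enumerate}[{\rm (i)}]
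\item\label{ci} For $w\in C$ we have $0\le\xi_C(w)-\|w\|\ll\|w\|e^{-2\sigma}$.
\item\label{cii} We have $\delta(C)\asymp e^{-2\sigma}$ and $\delta(C)=4e^{-2\sigma}\big(1+O(e^{-2a(C)})\big)$. The children of $C$ have depth at least $\sigma+a(C)-O(1)$, and their chords differ by $\pm\delta(C)\det(u+v,\cdot)$.
\item\label{ciii} We have $|\xi_C|=1+O(\sigma e^{-2\sigma})$, and $|\xi_D-\xi_C|\ll\sigma e^{-2\sigma}$ for all cones $D\subseteq C$.
\item\label{civ} If $S\le T$, and $D_1,D_2\in\mc P_T$ lie in different cones of $\mc P_S$, then $|\xi_{D_1}-\xi_{D_2}|\gg e^{-2S}$.
\end{enumerate}
\end{prop}

Since every sector contains a cone, \eqref{cii} shows that $\mc B$ is strictly convex. The proof of the proposition rests on an expansion along a single parabolic block.

\subsection{Parabolic blocks}
Let $(u,v)$ be a basis. The powers of the Dehn twist about $u$ fix $u$ and send $v$ to the vectors $v+nu$. They produce the block of cones $[u,v+nu]$. A cone whose thickness is small compared with its depth lies far inside such a block.

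\begin{lemma}\label{lem:twist}
Let $\lambda\coloneqq e^{\|u\|}$. There are $A,B>0$ with $AB=\coth^2\|u\|$ such that
\[
 t(v+nu)=A\lambda^n+B\lambda^{-n}\qquad(n\in\Z).
\]
Let $\varphi_{u,v}$ be the linear form with values $\log\lambda$ at $u$ and $\log A$ at~$v$. It is unchanged if $v$ is replaced by $v+nu$. It satisfies $\varphi_{u,v}\le\|\cdot\|$, hence $|\varphi_{u,v}|=1$, and
\begin{equation}\label{corner}
 (\varphi_{u,v}-\varphi_{u,-v})(v)=2\log\coth\|u\|\ge4e^{-2\|u\|}.
\end{equation}
If $[u,v]$ is a cone, then $A\asymp e^{\|v\|}$ and
\begin{equation}\label{second}
 \|v\|-\varphi_{u,v}(v)=\frac{1+O(A^{-2})}{A^2\sinh^2\|u\|}.
\end{equation}
\end{lemma}

\begin{proof}
The first identity in \eqref{fricke} is a linear recurrence for $t_n\coloneqq t(v+nu)$ with characteristic roots $\lambda^{\pm1}$. This gives the formula with real $A,B$. The second identity gives
\[
 -t(u)^2=(t_1-\lambda t_0)(t_1-\lambda^{-1}t_0)=-AB(\lambda-\lambda^{-1})^2.
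\]
So $AB=\coth^2\|u\|$, and $A,B>0$ because $A+B>0$. Replacing $v$ by $v+nu$ multiplies $A$ by $\lambda^n$. Replacing $v$ by $-v$ exchanges $A$ and $B$, which proves \eqref{corner}.

The function $\partial(w)\coloneqq\lim_{n\to\infty}(\|w+nu\|-n\|u\|)$ is sublinear and at most $\|w\|$. It equals $\varphi_{u,v}$ on the half-plane $\R u+\R_{\ge0}v$. On the opposite half-plane, $\partial(w)\ge-\partial(-w)=\varphi_{u,v}(w)$. Thus $\varphi_{u,v}\le\|\cdot\|$.

If $[u,v]$ is a cone, then $t_1\ge t_{-1}$, so $A\ge B$ and $\cosh\|v\|\le A\le2\cosh\|v\|$. In particular $A$ is bounded away from~$1$. We have
\[
 2\cosh\|v\|-2\cosh\log A=B-A^{-1}=\frac1{A\sinh^2\|u\|}.
\]
Between $\log A$ and $\|v\|$ the derivative of $2\cosh$ lies in $[A-A^{-1},A+B]$. As $B\ll A^{-1}$, the mean value theorem yields \eqref{second}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:chords}}
Let $w=mu+nv$ with real $m,n\ge0$. Then $m,n\ll\|w\|$, since $C$ lies in one of the six initial cones. By Lemma~\ref{lem:twist},
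\begin{equation}\label{sandwich}
 \varphi_{u,v}(w)\le\|w\|\le\xi_C(w)=\varphi_{u,v}(w)+O(ne^{-2\sigma}).
\end{equation}
This proves \eqref{ci}.

By \eqref{cosh} we have $\delta(C)\ll1$ and
\[
 \cosh\big(\sigma+\delta(C)\big)-\cosh\sigma=\big(P+\sqrt{P^2-1}\big)^{-1}.
\]
Here $P\asymp e^\sigma$ and $P=\frac14e^{\sigma+\delta(C)}(1+O(e^{-2a(C)}))$. The mean value theorem gives first $\delta(C)\asymp e^{-2\sigma}$ and then the asymptotic formula. The bound on the depth of a child holds because its defect is bounded. The chords of the two children agree at $u+v$ and differ by $\delta(C)$ at~$u$. This proves \eqref{cii}.

A linear form whose values at $u$ and $v$ are $O(e^{-2\sigma})$ has norm $O(\sigma e^{-2\sigma})$. Hence
\begin{equation}\label{tangent}
 |\xi_C-\varphi_{u,v}|\ll\sigma e^{-2\sigma}.
\end{equation}
Put $w_x\coloneqq(1-x)u+xv$ for $x\in[0,1]$. The function $F(x)\coloneqq\xi_C(w_x)-\|w_x\|$ is concave. By \eqref{sandwich} for both orders of $u,v$ we have $0\le F(x)\ll\min(x,1-x)e^{-2\sigma}$. So $F$ and its Lipschitz constant are $O(e^{-2\sigma})$. The affine function $(\xi_C-\xi_D)(w_x)$ agrees with $F$ at two points, and is therefore $O(e^{-2\sigma})$ at $x=0$ and $x=1$. This proves \eqref{ciii}.

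The chords of the cones of $\mc P_T$ are outer normals to the sides of a convex polygon inscribed in~$\mc B$. At a vertex $z/\|z\|$, with $z$ primitive, this polygon is supported by both forms that Lemma~\ref{lem:twist} attaches to~$z$. By \eqref{corner} its exterior angle there is $\gg e^{-2\|z\|}$. Each of the two ways around the polygon from $D_1$ to $D_2$ passes a vertex with $\|z\|\le S$. Hence the angle between $\xi_{D_1}$ and $\xi_{D_2}$ is $\gg e^{-2S}$, and \eqref{civ} follows. \qed

\subsection{Bounds on block lengths}\label{sec:arith}
Let $X$ be the modular torus. In Lemma~\ref{lem:twist}, $\lambda$ is then a unit of norm $1$ in a real quadratic field, and
\[
 A=\frac{t(v+u)-\lambda^{-1}t(v)}{\lambda-\lambda^{-1}}
\]
lies in the same field. Its conjugate is $B$, so its field norm is $t(u)^2/(t(u)^2-4)>1$. Thus $A$ and $\lambda$ are multiplicatively independent. By adding a multiple of $u$ to $v$ we can achieve $\|v\|\ll\|u\|$. For such a \emph{reduced} basis, both $\lambda$ and $A$ have height $O(\|u\|)$.

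\begin{lemma}\label{lem:excursion}
Let $X$ be the modular torus and $C\in\mc P_S$. Suppose that $k\ne0$ is an integral linear form with $\big|k/|k|-\xi_C\big|\le2e^{-S}$. Then
\[
 S\ll a(C)^2\log(2+|k|S).
\]
\end{lemma}

\begin{proof}
Write $C=[u,v]$ with $\|u\|=a(C)$, and let $\Lambda\coloneqq\det(k,\varphi_{u,v})$. By \eqref{tangent}, $\Lambda\ll|k|e^{-S}$. After passing to a reduced basis we have $\pm\Lambda=k(u)\log A-k(v)\log\lambda$. This is not zero, and the coefficients are $O(|k|S)$. Now apply \eqref{baker}.
\end{proof}

\subsection{A side-result}
Let $X$ be arbitrary again, and let $\zeta$ be the Riemann zeta function. The following statement is not used later.

\begin{prop}\label{prop:zeta}
The function $(s-2)\zeta(s)\sum_\gamma\ell(\gamma)^{-s}$, where $\gamma$ runs over the simple closed geodesics and $\Rea s>2$, extends to an entire function.
\end{prop}

\begin{proof}
We have to continue $(s-2)\sum_{w\ne0}\|w\|^{-s}$. For $a,b>0$ let $Z(s;a,b)$ be the sum of $(s-2)(ma+nb)^{-s}$ over all nonzero pairs of integers $m,n\ge0$, with weight $\frac12$ if $mn=0$. As for the Lerch transcendent in \cite[Appendix~A]{FP}, we use a Mellin transform:
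\[
 Z(s;a,b)=\frac{s-2}{4\Gamma(s)}\int_0^\infty\Big(\coth\frac{ay}2\coth\frac{by}2-1\Big)y^{s-1}\,dy.
\]
The bracket times $y^2$ is smooth and even in~$y$. We subtract Taylor polynomials on $[0,1]$. The resulting poles at $2,0,-2,\ldots$ are cancelled by the factor in front, so $Z$ is entire in~$s$. All derivatives of $x\coth x$ of positive order are bounded on~$\R$. Hence $\partial_aZ$ and $\partial_bZ$ grow at most polynomially in $a+b$, locally uniformly in $s$, as long as $a,b\gg1$.

For $C=[u,v]$ put $Z_C(s)\coloneqq Z(s;\|u\|,\|v\|)$. From $Z(s;a,b)=Z(s;a,a+b)+Z(s;a+b,b)$ we get, for the children $D_1,D_2$ of $C$,
\[
 Z_{D_1}(s)+Z_{D_2}(s)-Z_C(s)\ll\sigma(C)^{O(1)}e^{-2\sigma(C)}.
\]
The right hand side is summable over all cones. So $\sum_{C\in\mc P_S}Z_C$ converges locally uniformly on $\C$ as $S\to\infty$. For $\Rea s>2$ the limit is $(s-2)\sum_{w\ne0}\|w\|^{-s}$, by Proposition~\ref{prop:chords}\eqref{ci}.
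\end{proof}

\section{Counting simple closed geodesics}

Throughout this section let $\beta\coloneqq\frac32$ if $X$ is the modular torus, and $\beta\coloneqq1$ otherwise. Let $R$ be large and $T\coloneqq\log R$.

\begin{thm}\label{thm:count}
The number of primitive vectors of norm at most $R$ is
\[
 \frac6{\pi^2}\area(\mc B)R^2+O\big(RT^{2/3-\beta+\eps}\big).
\]
\end{thm}

This gives Theorem~\ref{thmB}, since $2N_X(L)$ is this number for $R=L/2$. For $\mc M(x)$ we use \eqref{markovcount} and $\arcosh(3x/2)=\log3x+O(x^{-2})$. The leading constant is $C_0$ by \eqref{zagier}.

For the proof we replace $\mc B$ by a polygon. Only few of its sides have slopes close to simple rational numbers, and these sides are short.

\subsection{The polygonal model}
Let $\mc B_T\subseteq\mc B$ be the polygon that is given by $\xi_C\le1$ in each $C\in\mc P_T$. By Proposition~\ref{prop:chords}\eqref{ci}, $\mc B\subseteq(1+\eta)\mc B_T$ for some $\eta\ll R^{-2}$. Let $V(y)$ and $V_T(y)$ count the nonzero lattice points in $y\mc B$ and $y\mc B_T$, respectively, and put
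\[
 E(y)\coloneqq V_T(y)-\area(\mc B_T)y^2.
\]

For $C=[u,v]\in\mc P_T$ write $a\coloneqq\|u\|\le b\coloneqq\|v\|$, so that $b\asymp T$. The part of $\mc B_T$ in $C$ has area $1/(2ab)$. We count the points $mu+nv$ with $ma+nb\le y$, giving weight $\frac12$ to the two boundary rays. For fixed $n$ the sum over $m$ is $x-\psi(x)$, where $x=(y-nb)/a$. The sum of $x$ over $0\le n\le y/b$, with weight $\frac12$ at $n=0$, is $y^2/(2ab)+O(b/a)$. Therefore
\begin{equation}\label{sawtooth}
 E(y)=-\sum_{C\in\mc P_T}\ \sum_{1\le n\le y/b}\psi\Big(\frac{y-nb}a\Big)+O(T^3).
\end{equation}

\begin{prop}\label{prop:E}
For $R^{2/3}\le y\le2R$ we have $E(y)\ll yT^{-\beta}(\log T)^4$.
\end{prop}

\begin{proof}
We apply \eqref{ET} with $H=T^4$ to the inner sums in \eqref{sawtooth}. The terms $N/H$ contribute $O(yT^{-3})$. So do all pairs $(C,h)$ for which $hb/a$ has distance more than $e^{-T/2}$ from $\Z$, because their geometric sums are $O(R^{1/2})$.

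For each remaining pair there is an integer $j$ with $|hb/a-j|\le e^{-T/2}$. Let $\tilde k$ be the integral form with $\tilde k(u)=h$ and $\tilde k(v)=j$. Write $\tilde k=rk$ with $k$ primitive and $1\le r\le T^4$. The form $\frac ah\tilde k-\xi_C$ vanishes at $u$ and has norm $O(T^2e^{-T/2})$. As $|\xi_C|=1+O(Te^{-2T})$, it follows that $r|k|\asymp h/a$ and
\begin{equation}\label{resonant}
 \big|k/|k|-\xi_C\big|\le e^{-T/3},\qquad |k|\ll T^4.
\end{equation}
The pair contributes $\ll y/(bh)\ll y/(abr)$, and $h$ is determined by $C$, $k$ and~$r$. Summing over $r$ we find
\begin{equation}\label{Ebound}
 E(y)\ll yT^{-3}+y\log T\sum_k\sum_C\frac1{ab},
\end{equation}
where $k$ is primitive and $(k,C)$ satisfies \eqref{resonant}.

For distinct $k$, the forms $k/|k|$ have distance $\gg T^{-8}$. By Proposition~\ref{prop:chords}\eqref{ciii}, the chords of all cones inside one member of $\mc P_{9\log T}$ are within $2T^{-9}$ of each other. Hence each such member gives rise to at most one $k$, and only $O((\log T)^2)$ forms $k$ occur.

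Now fix~$k$. By Proposition~\ref{prop:chords}\eqref{civ}, all $C$ satisfying \eqref{resonant} lie in a single cone $D\in\mc P_{T/10}$. Comparing areas gives
\[
 \sum_C\frac1{ab}\ll\frac1{a(D)T}.
\]
We always have $a(D)\gg1$. Moreover $\big|k/|k|-\xi_D\big|\le2e^{-T/10}$. So for the modular torus Lemma~\ref{lem:excursion} yields $a(D)\gg(T/\log T)^{1/2}$. Inserting these bounds into \eqref{Ebound} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
The number in question is $\sum_d\mu(d)V(R/d)$. Put $d_1\coloneqq\exp(T^{2/3+\eps})$ and $d_2\coloneqq RT^{-10}$.

By the prime number theorem, $\sum_{d\le x}\mu(d)\ll x(\log x)^{-30}$. This gives
\[
 R^2\sum_{d>d_2}\frac{\mu(d)}{d^2}\ll RT^{-2}
\]
and
\[
 \sum_{d>d_2}\mu(d)V(R/d)=\sum_{0<\|w\|<T^{10}}\ \sum_{d_2<d\le R/\|w\|}\mu(d)\ll RT^{-2}.
\]
Let $R_1\coloneqq(1+\eta)R$. Then $V_T(R/d)\le V(R/d)\le V_T(R_1/d)$, and so
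\[
 \sum_{d\le d_2}\big|V(R/d)-V_T(R/d)\big|\le\sum_{d\le d_2}\big(E(R_1/d)-E(R/d)\big)+O(1).
\]
Also $\area(\mc B_T)R^2=\area(\mc B)R^2+O(1)$. It therefore suffices to show that
\[
 \sum_{d\le d_2}f(d)E(y/d)\ll RT^{2/3-\beta+2\eps}\qquad\text{for $f\in\{1,\mu\}$ and $y\in\{R,R_1\}$.}
\]

The terms with $d\le d_1$ satisfy this bound by Proposition~\ref{prop:E}. We cut the remaining range into $O(T)$ dyadic intervals and insert \eqref{sawtooth}. Its error term contributes $O(T^3d_2)$ in total. For an interval starting at $D$ and a fixed cone, there are $O(R/(TD))$ values of~$n$. For each of them we have to bound
\[
 \sum_{d\in I}f(d)\,\psi\Big(\frac{y/a}d-\frac{nb}a\Big),
\]
where $I\subseteq[D,2D]$ is an interval. As $R/T\le y/a\ll R$, Lemma~\ref{lem:appendix} below shows that this sum is $O(DT^{-5})$. Since there are $O(T^2)$ cones, the total is $O(RT^{-3})$. \qed

\section{Repeated Markov numbers}\label{sec:repeat}

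Throughout this section let $X$ be the modular torus. We fix an integer $J\ge4$, let $R$ be large in terms of $J$, and put $K\coloneqq R^{1/J}$. Implied constants may depend on~$J$. Consider the $G$-orbits of primitive vectors whose norm lies in $(R,2R]$ and is also the norm of another such orbit. Let $\mc W$ contain one vector from each of them.

\begin{thm}\label{thm:repeat}
We have $\#\mc W\ll K^{22}R^{7/8}$.
\end{thm}

Theorem~\ref{thmC} follows by taking $J$ large and summing over dyadic~$R$.

Choose a permutation $w\mapsto w'$ of $\mc W$ that preserves norms and has no fixed point. We call the pairs $(w,w')\in\Z^4$ \emph{coincidences}. The \emph{rank} of a set of coincidences is the dimension of its span. Any two elements of $\mc W$ are linearly independent. So a set of rank $2$ lies on the graph of a matrix $g\in\GL_2(\Q)$, whose entries are quotients of integers of size $O(R^2)$.

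For $K\le S\le R$, a \emph{box of scale $S$} is a pair $(C,C')\in\mc P_S\times\mc P_S$. Since $\|w\|>S$, each coincidence lies in the interior of exactly one box of scale~$S$. The rank of a box is the rank of its set of coincidences. A box is \emph{crowded} if it contains at least two coincidences. It is \emph{regular} if its rank is at most $2$ and $a(C),a(C')\ge K$. All statements below remain true if the two components are exchanged.

We will pass through the scales $K^3,K^4,\ldots,K^J=R$ and keep track of the crowded boxes. Section~\ref{sec:blocks} shows that $w$ and $w'$ cannot both lie far inside parabolic blocks. Section~\ref{sec:regular} shows that a regular box has very few crowded descendants. The other boxes are treated in Section~\ref{sec:irregular}.

\subsection{Separation of parabolic blocks}\label{sec:blocks}

\begin{lemma}\label{lem:deep}
If a box $(C,C')$ of scale $S$ contains a coincidence, then
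\[
 a(C)\,a(C')\gg(S/\log R)^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose that $S\ge c\,a(C)^2a(C')^2\log R$ with a large constant $c$, and that $(w,w')$ lies in the box. Write $C=[u,v]$ with $\|u\|=a(C)$. Replacing $v$ by $v+nu$ for some $n\ge0$, we may assume that
\[
 w=q(v+yu),\qquad q\ge1 \text{ an integer},\quad 0\le y<1.
\]
Let $\lambda,A,B$ and $\varphi=\varphi_{u,v}$ be as in Lemma~\ref{lem:twist}, and put $t\coloneqq t(u)$. Then $A\gg e^{S/2}$. We use the same notation with primes for~$w'$.

By \eqref{sandwich}, $\varphi(w)-\varphi'(w')\ll Re^{-2S}$. In reduced bases the left hand side is a linear form in four logarithms, with coefficients $R^{O(1)}$. Two of the heights are $O(a(C))$ and two are $O(a(C'))$. By \eqref{baker} it vanishes, that is,
\[
 (A\lambda^y)^q=(A'\lambda'^{y'})^{q'}.
\]
This number is larger than its conjugate $(B\lambda^{-y})^q$. So it is irrational, and $\Q(\lambda)=\Q(\lambda')$. Taking field norms we get
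\[
 \Big(\frac{t^2}{t^2-4}\Big)^q=\Big(\frac{t'^2}{t'^2-4}\Big)^{q'}.
\]
Neither base is a perfect power in~$\Q$. Indeed, in lowest terms the numerator exceeds the denominator by $1$, $2$ or $4$, whereas distinct $k$-th powers of positive integers, $k\ge2$, differ by $3$ or by at least~$5$. Hence $t=t'$, $q=q'$ and $A\lambda^y=A'\lambda^{y'}$.

We now compare the second terms. We apply Proposition~\ref{prop:chords}\eqref{ci} to the cone $[v,v+u]$, and \eqref{second} to $v$ and $v+u$. This gives
\[
 \|w\|-\varphi(w)=\frac{q\,\alpha}{A^2\sinh^2\|u\|}+O(RA^{-4}),\qquad \alpha\coloneqq1-y+y\lambda^{-2},
\]
and likewise for~$w'$. The left hand sides for $w$ and $w'$ are equal. Therefore
\[
 \alpha-(A/A')^2\alpha'\ll R\lambda^6e^{-S}.
\]
As $A/A'=\lambda^{y'-y}$, this element of $\Q(\lambda)$ has height $O(a(C)+\log R)$. By Liouville's inequality it is zero.

The field norm of $A/A'$ is $1$, and that of $\alpha$ is $1+y(1-y)(t^2-4)$. So $y'=y$ or $y'=1-y$. In the second case $0<y<1$, and the equation $\lambda^{2y}\alpha=\lambda^{2y'}\alpha'$ reads
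\[
 \frac{\sinh(2y\|u\|)}{y}=\frac{\sinh(2(1-y)\|u\|)}{1-y}.
\]
This forces $y=\frac12$. Thus in both cases $y=y'$, and then $A=A'$ and $B=B'$. It follows that the matrix sending $(u,v)$ to $(u',v')$ preserves the traces of $u$, $v$ and $u+v$. So it lies in $G$, and it sends $w$ to~$w'$. This is a contradiction.
\end{proof}

\subsection{Coincidences of rank two}

\begin{lemma}\label{lem:ranktwo}
Let $\mc F$ be a set of coincidences of rank at most $2$, and let $K\le S\le S'\le R$.
\begin{enumerate}[{\rm (i)}]
\item\label{ri} If $\#\mc F\ge3$ and all first components lie in one cone of depth at least $S+K/2$, then all second components lie in one cone of $\mc P_S$.
\item\label{rii} If $\mc F$ lies in a box $(C,C')$ of scale $S$, and $U\coloneqq\max(a(C),a(C'))$, then $\mc F$ meets $O(S'^2/(SU))$ boxes of scale~$S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_1,w_3$ be the outermost first components, and let $w_2=xw_1+yw_3$ be another one. Then $x,y\ge R^{-O(1)}$ and $w_2'=xw_1'+yw_3'$. Let $\xi$ be the linear form that agrees with the norm at $w_1'$ and $w_3'$, and let $F\coloneqq\xi-\|\cdot\|$. Using $\|w_i'\|=\|w_i\|$ and Proposition~\ref{prop:chords}\eqref{ci} we find
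\[
 F(w_2')=x\|w_1\|+y\|w_3\|-\|w_2\|\ll Re^{-2S-K}.
\]
All second components lie between $w_1'$ and $w_3'$. If \eqref{ri} fails, then there is a primitive vector $z=\tilde xw_1'+\tilde yw_3'$ with $\|z\|\le S$ and $\tilde x,\tilde y>0$. Let $\varphi_1,\varphi_3$ be the forms of Lemma~\ref{lem:twist} at $z$ on the sides of $w_1'$ and $w_3'$, respectively. By \eqref{corner},
\[
 F(z)\ge\tilde x\varphi_1(w_1')+\tilde y\varphi_3(w_3')-\varphi_1(z)=\tilde y(\varphi_3-\varphi_1)(w_3')\ge R^{-O(1)}e^{-2S}.
\]
On the sector spanned by $w_1'$ and $w_3'$, the function $F$ is nonnegative and superadditive. Hence $F(w_2')\ge\min(x/\tilde x,y/\tilde y)F(z)\ge R^{-O(1)}e^{-2S}$. This contradiction proves \eqref{ri}.

For \eqref{rii} assume that $U=a(C)$. By \eqref{children}, $C$ is a union of $O(S'^2/(SU))$ cones of $\mc P_{2S'}$. By \eqref{ri}, the elements of $\mc F$ with first component in one of these cones meet at most two boxes of scale~$S'$.
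\end{proof}

\subsection{Regular boxes}\label{sec:regular}

\begin{prop}\label{prop:regular}
Let $K^3\le S\le R/K$. A regular box of scale $S$ contains $O(K^{1/2})$ crowded boxes of scale~$KS$.
\end{prop}

\begin{proof}
Let $(C,C')$ be the box. We may assume that it has rank $2$, with matrix~$g$. Put $\Delta\coloneqq|\det g|$. We write $x\approx y$ if $|x-y|\le R^{O(1)}e^{-K}$. For rational numbers with numerators and denominators of size $R^{O(1)}$, this implies $x=y$. All cones inside $C$ or $C'$ have thickness at least $K$, so each step to a child increases the depth by at least $K-O(1)$.

Suppose that a pair of cones $(D,D')$ in the box contains two coincidences. Evaluating at their first components and using Proposition~\ref{prop:chords}\eqref{ci} gives
\begin{equation}\label{match}
 |\xi_D-\xi_{D'}\circ g|\ll R^2\big(e^{-2\sigma(D)}+e^{-2\sigma(D')}\big).
\end{equation}

A cone of $\mc P_{KS-K/2}$ inside $C'$ contains at most two cones of $\mc P_{KS}$. By Lemma~\ref{lem:ranktwo}\eqref{ri}, at most two crowded boxes of scale $KS$ therefore share a given first cone. The same holds for second cones. So we can select at least a third of them, say $(C_i,C_i')$ for $1\le i\le n$, such that the $C_i$ are distinct and the $C_i'$ are distinct. We number them according to the position of the~$C_i$. Since $g$ preserves betweenness, the $C_i'$ are then in order as well. We have to bound~$n$.

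\emph{A relation between two boxes.} Take two of the selected boxes. Let $E$ be the smallest cone containing their first cones, let $z$ be the sum of its generators, and let $\delta\coloneqq\delta(E)$. Define $E',z',\delta'$ in the same way from the second cones. The two boxes lie in different children of $E$, and in different children of~$E'$. We apply \eqref{match} to the two resulting pairs of children and subtract. By Proposition~\ref{prop:chords}\eqref{cii},
\[
 \big|\delta\det(z,\cdot)\pm\delta'\det(z',g\,\cdot)\big|\ll R^2e^{-2K}(\delta+\delta').
\]
Both determinants are nonzero rational forms of height $R^{O(1)}$. It follows that $|\log(\delta/\delta')|\ll\log R$, and so $\|z\|-\|z'\|\ll\log R$. Evaluating at $z$ gives $\det(z',gz)\approx0$. Hence
\[
 gz=\rho z'\qquad\text{with $\rho\in\Q$.}
\]
Here $\rho>0$, because $z$ lies between two first components. Now $\det(z',g\,\cdot)=\pm(\Delta/\rho)\det(z,\cdot)$, so that $\delta/\delta'\approx\Delta/\rho$. Evaluating \eqref{match} at $z$, for one pair of children, yields
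\begin{equation}\label{normz}
 \|z\|-\rho\|z'\|\ll R^3e^{-2K}(\delta+\delta').
\end{equation}
In particular $\frac12\le\rho\le2$. With the asymptotic formula for the defect we arrive at
\begin{equation}\label{rho}
 2(1-\rho)\|z'\|\approx\log(\Delta/\rho).
\end{equation}

\emph{The case $\Delta\ne1$.} By \eqref{rho} we have $\rho\ne1$, and $\rho$ determines $\|z'\|$ up to an error less than~$1$. Let $d\ll R^2$ be a common denominator of the entries of~$g$. As $z$ and $z'$ are primitive, $d\rho$ is an integer that divides $\det(dg)$. By the divisor bound, $\rho$ takes $O(K^{1/2})$ values.

The $n-1$ pairs of consecutive boxes give $n-1$ distinct vectors $z'$, all of norm at most~$KS$. They lie in $C'$, whose angle is $O(1/(KS))$. So the vectors $z'$ belonging to one value of $\rho$ are within bounded distance of each other. Hence $n\ll K^{1/2}$.

\emph{The case $\Delta=1$.} We show that $n\le2$. Otherwise apply the above to the boxes numbered $1$ and~$3$. Since $|\log\rho|\le2|1-\rho|$, the relation \eqref{rho} gives $\rho\approx1$. So $gz=z'$. By \eqref{normz} the integers $t(z)$ and $t(z')$ differ by less than $1$, and are thus equal.

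By symmetry we may assume that $C_2$ lies between $z$ and~$C_3$. Then $C_2'$ lies between $z'$ and~$C_3'$. Thus $z\notin C_3$ and $z'\notin C_3'$. Consequently there are cones $[z,v]\subseteq E$ and $[z',v']\subseteq E'$ such that
\[
 C_3\subseteq D\coloneqq[v,v+z],\qquad C_3'\subseteq D'\coloneqq[v',v'+z'].
\]
We have $\xi_D(z)=\|z\|-\delta([z,v])$, and likewise for~$D'$. So \eqref{match}, evaluated at $z$, gives $\delta([z,v])/\delta([z',v'])\approx1$. By Proposition~\ref{prop:chords}\eqref{cii}, $\|v+z\|\approx\|v'+z'\|$.

Since $\Delta=1$, and $gv$ and $v'$ lie on the same side of $z'$, we have $gv=v'+\theta z'$ with $\theta\in\Q$. Evaluating \eqref{match} at $v+z$ gives $\theta\,\xi_{D'}(z')\approx0$. Hence $\theta=0$ and $gv=v'$. Finally, \eqref{match} at $v$ and $v+z$ shows that $t(v)=t(v')$ and $t(v+z)=t(v'+z')$, because in both cases the difference is an integer of absolute value less than~$1$. Thus $g\in G$. This is impossible, as $w'=gw$ for a coincidence $(w,w')$.
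\end{proof}

\subsection{Irregular boxes}\label{sec:irregular}

\begin{prop}\label{prop:irregular}
Let $K^3\le S\le R/K$. All coincidences that lie in irregular boxes of scale $S$ are contained in $O(K^{16}S^{1/2})$ boxes of scale~$KS$.
\end{prop}

\begin{proof}
There are $O(K^{12})$ boxes of scale $K^3$. We fix one of them, $(C_*,C_*')$, and consider only the coincidences in it. It suffices to obtain the bound $O(K^3(S\log R)^{1/2})$ for these.

For a box $(C,C')$ of scale $S$, the form $\Phi(w,w')\coloneqq\xi_C(w)-\xi_{C'}(w')$ is $O(Re^{-2S})$ at each of its coincidences. These are integer vectors of size $O(R)$. By Cramer's rule, the restriction of $\Phi$ to their span has norm at most $R^{O(1)}e^{-2S}$. In particular no box has rank~$4$.

\emph{Suppose that $(C_*,C_*')$ has rank $3$.} Its coincidences span a hyperplane $k(w)=k'(w')$, where $k,k'$ are integral forms of norm $O(R^3)$. For each box $(C,C')$ of scale $S$ and rank $3$ inside it, $\Phi$ is within $R^{O(1)}e^{-2S}$ of a multiple of $k(w)-k'(w')$. We choose the sign of $(k,k')$ such that $k$ is positive at one first component. Applied to $(C_*,C_*')$ itself, the preceding observation shows that $k$ and $k'$ are positive on $C_*\smallsetminus\{0\}$ and $C_*'\smallsetminus\{0\}$, respectively. Applied to $(C,C')$, it then gives
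\[
 \big|k/|k|-\xi_C\big|\le e^{-S},\qquad \big|k'/|k'|-\xi_{C'}\big|\le e^{-S}.
\]
By Proposition~\ref{prop:chords}\eqref{civ}, all these boxes lie in a single pair $(D,D')$ of cones of $\mc P_{S/4}$. By Proposition~\ref{prop:chords}\eqref{ciii} and Lemma~\ref{lem:excursion},
\[
 a(D),\,a(D')\gg(S/\log R)^{1/2}.
\]
The case $S=K^3$ shows that $a(C_*),a(C_*')\ge K$. So the irregular boxes under consideration are exactly those of rank~$3$.

Every coincidence satisfies $\|w\|/k(w)=\|w'\|/k'(w')$. As $\mc B$ is strictly convex, each side is a function of the direction with at most two intervals of strict monotonicity. Hence the coincidences form at most four chains, along each of which both directions move monotonically. By \eqref{children}, $D$ and $D'$ each consist of $O(K^2(S\log R)^{1/2})$ cones of $\mc P_{KS}$. A chain meets at most as many boxes in $(D,D')$ as the sum of these two numbers. This gives the required bound.

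\emph{Suppose that $(C_*,C_*')$ has rank at most $2$.} An irregular box $(C,C')$ of scale $S$ inside it then has, by symmetry, $a(C)<K$. The shorter generator of $C$ must be the shorter generator of $C_*$, so there is only one such cone~$C$. Let $\mc F$ be the set of coincidences with first component in $C$, and assume that $\#\mc F\ge3$. By Lemma~\ref{lem:ranktwo}\eqref{ri}, $\mc F$ lies in one box $(D,D')$ of scale~$S/2$. As $a(D)<K$, Lemma~\ref{lem:deep} gives $a(D')\gg K^{-1}(S/\log R)^{1/2}$. By Lemma~\ref{lem:ranktwo}\eqref{rii}, $\mc F$ meets $O(K^3(S\log R)^{1/2})$ boxes of scale~$KS$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:repeat}}
Let $n_j$ be the number of crowded boxes of scale~$K^j$. We have $n_3\ll K^{12}$. By Propositions~\ref{prop:regular} and~\ref{prop:irregular}, $n_{j+1}\ll K^{1/2}n_j+K^{16+j/2}$. Hence
\[
 n_j\ll K^{16+j/2}\qquad(3\le j\le J).
\]

At most $O(K^{12})$ coincidences lie in no crowded box of scale~$K^3$. We assign each of the others to its crowded box of largest scale $S=K^j$, where $3\le j\le J$. If $j<J$, then the coincidence is alone in its box of scale~$KS$. So by Proposition~\ref{prop:irregular}, the irregular boxes with $j<J$ receive $O(K^{16}R^{1/2})$ coincidences altogether.

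Any other crowded box $(C,C')$ of scale $S$ receives $O(K^2S/U)$ coincidences, where $U\coloneqq\max(a(C),a(C'))$. For $j<J$ this is Lemma~\ref{lem:ranktwo}\eqref{rii}. For $j=J$ it holds because, by \eqref{children}, the thicker cone contains $O(R/U)$ primitive vectors of norm at most~$2R$.

Let $i\ge3$ be minimal with $U\le K^i$. Then $i\le j$ and $U\gg K^{i-3}$. Lemma~\ref{lem:deep} gives $K^i\ge U\gg(S/\log R)^{1/4}$. The box of scale $K^i$ that contains $(C,C')$ is crowded, and the shorter generators of $C$ and $C'$ are generators of its cones. So at most $4n_i$ crowded boxes of scale $S$ have this value of~$i$. Together they receive
\[
 \ll n_i\,\frac{K^2S}{K^{i-3}}\ll K^{21}S\,K^{-i/2}\ll K^{22}S^{7/8}
\]
coincidences. Summing over $i$ and $j$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thmA}}
By Theorem~\ref{thmC}, $\mc M(m_n)=n+O(y^{7/8+\eps})$, where $y\coloneqq\log3m_n$. Theorem~\ref{thmB} now gives
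\[
 n=C_0y^2+O\big(y(\log y)^{-5/6+\eps}\big).
\]
Hence $y=\sqrt{n/C_0}+O((\log n)^{-5/6+\eps})$. \qed

\section{No power saving for general tori}\label{sec:sharp}

In this section we will prove Proposition~\ref{propD}. The obstruction is a parabolic block whose limiting side has rational slope. For the modular torus this was excluded in Section~\ref{sec:arith}.

\begin{proof}[Proof of Proposition~\ref{propD}]
Fix a basis $(u,v)$. The numbers $\lambda>1$ and $A>0$ of Lemma~\ref{lem:twist} are global coordinates on Teichm\"uller space; they are a reparametrization of the Fenchel--Nielsen coordinates. So the tori with $\log A/\log\lambda\in\Q$ are dense. For such a torus we have $\varphi_{u,v}=\kappa k$, with $\kappa>0$ and a primitive integral form~$k$.

Let $p$ be a large prime. One cone of $\mc P_{\log p}$ has the form $[u,v+nu]$, and its angle is $\asymp1/\log p$. It contains $\asymp p/\log p$ lattice points with $k(w)=p$. Such a point is primitive unless it is divisible by $p$, which happens for at most one of them. By \eqref{sandwich}, all these points have norm $\kappa p+O(1/p)$. Thus $N_X$ increases by $\gg p/\log p$ on an interval of length $O(1/p)$ around $2\kappa p$. On this interval $c_XL^2$ changes only by~$O(1)$.
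\end{proof}

\appendix

\section{Sawtooth sums with the M\"obius function}

In the proof of Theorem~\ref{thm:count} we used the following estimate of Walfisz type.

\begin{lemma}\label{lem:appendix}
Let $f\in\{1,\mu\}$ and $\theta\in\R$. Let $x$ be large, and suppose that
\[
 \exp\big((\log x)^{2/3+\eps}\big)\le D\le x(\log x)^{-6}.
\]
Then for each interval $I\subseteq[D,2D]$,
\[
 \sum_{d\in I}f(d)\,\psi(x/d+\theta)\ll D(\log x)^{-5}.
\]
\end{lemma}

We deduce it from a special case of the equidistribution proposition in \cite[Section~1]{MRSTT}. Let $\eps',A>0$ and $P\ge2$, let $4\le y\le\exp((\log P)^{3/2-\eps'})$, and let $I'\subseteq[P,2P]$ be an interval. Then, with $p$ running over primes,
\begin{equation}\label{primes}
 \sum_{p\in I'}e(y/p)=\int_{I'}e(y/t)\,\frac{dt}{\log t}+O_{\eps',A}\big(P(\log P)^{-A}\big).
\end{equation}
Integration by parts shows that the integral is $O(P^2/y)$.

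\begin{proof}[Proof of Lemma~\ref{lem:appendix}]
Put $P_0\coloneqq\exp((\log x)^{2/3+\eps/2})$. Write $d=pm$, where $p$ is the largest prime factor of~$d$. By \cite[Theorem~III.5.1]{Tenenbaum}, the number of $d\le2D$ with $p\le P_0$ is $O\big(D\exp(-\frac12(\log x)^{\eps/2})\big)$. The number with $p>P_0$ and $p\mid m$ is $O(D/P_0)$. We discard both sets.

For the remaining $d$ we have $f(d)=f(p)f(m)$, and $f(p)$ does not depend on~$p$. For fixed $m\le2D/P_0$, the prime $p$ runs through an interval $I'\subseteq[P,2P]$, where $P\coloneqq D/m\ge P_0/2$. We apply \eqref{ET} with $H=(\log x)^6$, and then \eqref{primes} with $y=hx/m$, which lies in $[4,x^2]$. This is admissible if $\eps'$ is small enough. With $A=12$ we obtain
\[
 \sum_{p\in I'}\psi\Big(\frac{x/m}p+\theta\Big)\ll\frac PH+\sum_{h\le H}\frac1h\Big(\frac{PD}{hx}+\frac P{(\log x)^8}\Big)\ll\frac D{m(\log x)^6}.
\]
Summation over $m$ completes the proof.
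\end{proof}

\end{document}
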